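\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\vp}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The bifurcation diagram near a degenerate neckpinch]
{The Bifurcation Diagram of Mean Curvature Flow near a Degenerate Neckpinch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peanut solutions of mean curvature flow, and more generally degenerate neckpinches, are known to be unstable. In this paper we determine the singularities of all nearby solutions. Suppose that a closed mean convex flow in $\R^{n+1}$ has a degenerate neckpinch of finite order $m$. No symmetry is assumed. To every small perturbation of the initial hypersurface we attach a real polynomial of degree $m$, and we show that the singularities which replace the given one correspond exactly to its critical points. Minima give nondegenerate neckpinches, maxima give round points, and degenerate critical points give degenerate neckpinches of the same order. At the first singular time the coefficients of the polynomial are independent coordinates on the space of initial data, so the bifurcation diagram is that of the catastrophe $A_{m-1}$. In particular, Hamilton's peanut lies on the codimension two edge of a cusp. Away from this edge, the wall between round points and neckpinches consists of cubic neckpinches, and it is crossed with critical exponents $1/2$ and $3/2$.
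\end{abstract}

\maketitle

\section{Introduction}

Let $M_0\subset\R^{n+1}$, $n\ge2$, be a smooth, closed, connected, embedded hypersurface with positive mean curvature. For small $\vp\in\fB:=C^{2,1/2}(M_0)$ let $M^\vp$ be the normal graph of $\vp$ over $M_0$. The mean curvature flow starting at $M^\vp$ continues through its singularities as a level set flow. It reaches a point $x$ of the enclosed region at the \emph{arrival time} $\vartheta_\vp(x)$, and at time $t$ it bounds $K^\vp_t=\{\vartheta_\vp\ge t\}$. We study how the singularities of this family depend on $\vp$.

The basic example is Hamilton's. In a family of dumbbells whose thin members pinch and whose thick members shrink to a round point, some intermediate member must do neither. Such \emph{peanut solutions} were constructed by Altschuler, Angenent and Giga \cite{AAG}. Angenent and Vel\'azquez \cite{AV} found rotationally symmetric degenerate neckpinches governed by each Hermite polynomial $H_m$, $m\geq3$. Angenent, Daskalopoulos and \v Se\v sum \cite{ADS3} proved that the $4$-peanut is unstable. They showed that symmetric perturbations, made shortly before the singular time, can produce a round point or a nondegenerate neckpinch, and that ancient ovals appear as limits in the first case. Appendix B of \cite{ADS3} also reports that the data with the peanut's asymptotics form a submanifold of finite codimension.

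Much is now known without symmetry. Nondegenerate neckpinches are stable, by Sun and Xue \cite{SX2}; see also \cite{CDS}. They are generic, by Sz\'ekelyhidi \cite{Sz} at the first singular time in $\R^3$, and by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} at all times. Sun, Wang and Xue \cite{SWX} found the leading asymptotics at degenerate singularities. In the opposite direction, Chen \cite{Ch} prescribed degenerate neckpinches at successive singular times of rotationally symmetric flows.

These results remove a degenerate neckpinch, or construct one. Hamilton's example shows that in a family of flows they cannot always be removed. The remaining question is what \emph{all} the flows near a degenerate neckpinch do, and how the different behaviors are arranged in the space of initial data. To answer it we use the following terminology, the first part of which follows \cite{SX1,SWX}.

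\begin{definition}
A singular point is a \emph{round point} if its tangent flow is a sphere, and a \emph{neckpinch} if its tangent flow is $S^{n-1}\times\R$. A neckpinch is \emph{degenerate} if the rescaled flow converges to the cylinder exponentially fast on compact sets, and \emph{nondegenerate} otherwise.
\end{definition}

\begin{definition}\label{def-order}
Let $(x_0,t_0)$ be a degenerate neckpinch whose axis has direction $e$. For a small fixed $\rho_0>0$, the \emph{pinch function}
\[
\cT(z)=\max\{\vartheta(x):\ \langle x-x_0,e\rangle=z,\ |x-x_0|\le\rho_0\}
\]
is the time at which the cross section at height $z$ disappears. The neckpinch has \emph{order} $m$ and \emph{leading coefficient} $a\ne0$ if $\cT(z)=t_0+az^m+o(z^m)$. It has infinite order if $\cT(z)-t_0=O(z^m)$ for all $m$.
\end{definition}

We will see that every degenerate neckpinch has an order $m\in\{3,4,\dots,\infty\}$. Recall that a map $A$ is \emph{strictly differentiable} at a point if its difference from its linearization has arbitrarily small Lipschitz constant near that point. Our main result is the following.

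\begin{theorem}\label{thm-main}
Let $X_0=(x_0,t_0)$ be a degenerate neckpinch of the flow of $M_0$, with finite order $m$ and leading coefficient $a$. There are a spacetime neighborhood $\cN$ of $X_0$, a neighborhood $\cU$ of $0$ in $\fB$, and a Lipschitz map $A=(A_1,\dots,A_{m-2}):\cU\to\R^{m-2}$ with $A(0)=0$, such that the polynomials
\[
P_\vp(s)=as^m+A_{m-2}(\vp)s^{m-2}+\dots+A_1(\vp)s
\]
have the following properties.
\begin{enumerate}[\upshape(a)]
\item For every $\vp\in\cU$, the singular points in $\cN$ of the flow of $M^\vp$, listed along the axis, are in one to one correspondence with the real critical points of $P_\vp$, listed in increasing order. A nondegenerate minimum corresponds to a nondegenerate neckpinch, and a nondegenerate maximum to a round point. A critical point $s_*$ at which $P_\vp(s)-P_\vp(s_*)\sim a_*(s-s_*)^j$, with $j\ge3$ and $a_*\neq0$, corresponds to a degenerate neckpinch of order $j$ whose leading coefficient has the sign of $a_*$.
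\item Let $\lambda=\sum_j|A_j(\vp)|^{1/(m-j)}$. There are numbers $z_\vp,t_\vp$ such that, as $\vp\to0$, the singular point corresponding to $s_*$ has axial coordinate $z_\vp+s_*+o(\lambda)$ and time $t_\vp+P_\vp(s_*)+o(\lambda^m)$.
\item If $t_0$ is the first singular time, then $A$ is strictly differentiable at $0$ and $DA(0)$ is onto. Hence $A$ is a linear projection in a bi-Lipschitz chart of $\fB$. If moreover $X_0$ is the only singular point at time $t_0$, then $A^{-1}(0)$ is a $C^1$ submanifold of codimension $m-2$.
\end{enumerate}
\end{theorem}

Thus a neckpinch of order $m$ breaks into at most $m-1$ singular points. Under the hypothesis of (c), every pattern that a polynomial of degree $m$ with leading coefficient $a$ can display is produced by arbitrarily small perturbations at the \emph{initial} time, and no other pattern occurs. The correspondence in (a) is exact, and it includes the singularities that form after the flow has already become singular. For the peanut it gives the complete phase portrait.

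\begin{corollary}\label{cor-peanut}
Let $M_0$ be the initial hypersurface of a mean convex $4$-peanut, as in \cite{ADS3}. Then Theorem \ref{thm-main} applies with $m=4$ and $a<0$. Put $\Delta=8A_2^3-27|a|A_1^2$. For all small $\vp$, the complete list of singularities of the flow of $M^\vp$ is
\begin{enumerate}[\upshape(i)]
\item one round point, if $\Delta<0$;
\item a nondegenerate neckpinch followed by two round points, if $\Delta>0$;
\item a neckpinch of order $3$ followed by one round point, if $\Delta=0$ and $A\ne0$;
\item one neckpinch of order $4$, at which the flow vanishes, if $A=0$.
\end{enumerate}
\end{corollary}

So the boundary of the basin of the round point is a cusp, and the peanuts form its edge, which has codimension two. A reflection symmetric family such as Hamilton's must pass through the edge, because configuration (iii) is not symmetric. The rest of the wall consists of cubic neckpinches, which obey the following scaling laws.

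\begin{corollary}\label{cor-fold}
Suppose that the only singularity at the first singular time is a neckpinch of order $3$. The nearby data with a degenerate neckpinch in $\cN$ form a $C^1$ hypersurface. Let $\vp_\epsilon$ be a suitably oriented $C^1$ path crossing it transversally at $\vp_0=0$. For small $\epsilon<0$ the flow is smooth in $\cN$. For small $\epsilon>0$ it has exactly two singular points there, a nondegenerate neckpinch and a later round point. Their axial distance $d_\epsilon$ and the time $T_\epsilon$ between them satisfy, for some $c>0$,
\[
d_\epsilon=(c+o(1))\,\epsilon^{1/2},\qquad T_\epsilon=\bigl(\tfrac12|a|+o(1)\bigr)d_\epsilon^3 .
\]
\end{corollary}

We do not unfold neckpinches of infinite order, such as those of the marriage ring, or cylinders with more than one flat direction.

Several ideas in the proof have earlier sources. Time translates of a solution serve as barriers in \cite{ADS3}. Approximation of a nearly cylindrical flow to arbitrary order by finitely many modes is the theme of Bamler and Lai \cite{BL}. Polynomial approximations of all orders yield a smooth object in the work of Franceschini and Zato\'n \cite{FZ} on the obstacle problem. Our new ingredient is a function of one variable, of high regularity, whose zeros record the singular points with their exact multiplicities.

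\section{Mean convex flows near a neck}

\subsection{The rescaled flow}
We put $x_0=0$, let the axis be the last coordinate direction $e$, and write $x=(x',z)$. A \emph{frame} $g=(x,t,Q)$ consists of a \emph{center} $(x,t)$ and a rotation $Q$. Let $g_0=(0,t_0,I)$. To a pair $p=(\vp,g)$ we associate
\[
K(\tau)=e^{\tau/2}Q^{-1}\bigl(K^\vp_{t-e^{-\tau}}-x\bigr).
\]
In the rescaled space we use coordinates $(\rho\theta,y)$ with $\theta\in S^{n-1}$. Let $\varrho=\sqrt{2(n-1)}$. We say that $K(\tau)$ is a \emph{graph on $|y|\le R$} if its part in $\{\rho\le R,\ |y|\le R\}$ is given by $\rho\le\varrho+u(\theta,y,\tau)$. Then
\begin{equation}\label{eq-u}
u_\tau=\cL u+\cE(u),\qquad \cL u=\varrho^{-2}\Delta_\theta u+u_{yy}-\tfrac y2u_y+u .
\end{equation}
The nonlinearity $\cE$ is a smooth, rotation invariant function of $(u,\nabla u,\nabla^2u)$. It vanishes to second order at $0$ and does not involve $y$ or $\tau$ explicitly.

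The eigenfunctions of $\cL$ in $L^2(e^{-y^2/4})$ are products of spherical harmonics and monic Hermite polynomials $H_j(y)$. We put $\psi_j=\frac\varrho2H_j$, which has eigenvalue $1-\frac j2$. The positive eigenvalues belong to $\psi_0,\psi_1,\theta_i$, and the kernel is spanned by $\psi_2$ and the $y\theta_i$. Let $\Pi_+$ be the projection onto the positive modes, and $\Pi_0$ the projection onto the space $V_0$ of nonnegative modes. The largest negative eigenvalue is $-\mu$, where $\mu=\min\{\frac12,\frac1{n-1}\}$.

Suppose the frame moves, with time velocity $\dot t$, transversal velocity $\xi$, axial velocity $v$, and angular velocity $\omega$ of its axis. At fixed $\tau$ the graph function changes at the rate
\begin{equation}\label{eq-move}
\partial u=-\dot t e^{\tau}\psi_0-e^{\tau/2}\xi\cdot\theta+e^{\tau/2}v\,u_y-y\,\omega\cdot\theta+\mathrm{Err}.
\end{equation}
Here $|\mathrm{Err}|\le C(|u|+|\nabla u|+|\nabla^2u|)\bigl(|\dot t|e^\tau+|\xi|e^{\tau/2}+|\omega|(1+|y|)\bigr)$, as long as $u$ is small in $C^2$. The rate of spin about the axis will always be $O(|\omega|)$, and it only contributes to $\mathrm{Err}$.

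\subsection{Norms}
We use
\[
|w|_R=\sup_{|y|\le R}e^{-|y|}|w|,\qquad
\|w\|_R=\sup_{|y|\le R-1}e^{-|y|}\|w\|_{C^{2,1/2}(S^{n-1}\times[y-1,y+1])},
\]
and let $\cX$ be the Banach space with norm $\|w\|=\|w\|_\infty$. If $w$ is only considered on $|y|\le R$, we multiply it by a cutoff $\chi$, equal to $1$ on $|y|\le R-2$ and supported in $|y|\le R-1$, before applying a projection or $e^{s\cL}$. Enlarging $R$ to $R'$ changes a projection by $O(e^{-R^2/5})|w|_{R'}$, which will always be negligible. The bounds we need for $e^{s\cL}$ are in Appendix~\ref{app}.

\subsection{Known results}
Throughout, $\vp$ is small and centers are close to $X_0$.
\begin{enumerate}[(K1)]
\item \cite{Wh1,Wh2,Wh3,HK} The flows $K_t^\vp$ are uniformly noncollapsed. They depend continuously on $\vp$, and the convergence is smooth near regular points. Any sequence of them, parabolically dilated about such centers by factors tending to infinity, subconverges to an ancient noncollapsed flow of convex sets, which is smooth until it disappears. The convergence is smooth near regular points of the limit, so limits of singular points are singular. Tangent flows at singular points, and blow-downs of nonflat limits, are spheres or generalized cylinders.
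\item \cite{ADS1,ADS2,BC,CHH,CHHW} If the blow-down of such a limit is $S^{n-1}\times\R$, then the limit is a shrinking cylinder, a bowl soliton, or an ancient oval. Rescale it about any center, with its own axis. As $\tau\to-\infty$ we have, on compact sets, $u=O(e^{\tau/2})$ in the first two cases, and $u=-(\psi_2+o(1))/(2|\tau|)$ in the third.
\item \cite{CM,SX1,SWX} A neckpinch has a unique axis. If it is nondegenerate, then $u=(\psi_2+o(1))/(2\tau)$ on compact sets as $\tau\to\infty$.
\end{enumerate}
Since the hypersurfaces $M^\vp$ are uniformly mean convex, the flow of $M^\vp$ lies inside $M^{\tilde\vp}$ after time $C\|\vp-\tilde\vp\|$. The avoidance principle gives
\begin{equation}\label{eq-lip}
|\vartheta_\vp-\vartheta_{\tilde\vp}|\le C\|\vp-\tilde\vp\| .
\end{equation}
This is the only quantitative information we use about the singular part of the flow.

\section{Set up and outline of the proof of Theorem \ref{thm-main}}

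Near the axis, a nearly cylindrical flow disappears at a time $t(z)$ which varies slowly with the height $z$. One expects singularities at the critical points of $t(z)$. However, the true pinch time is not regular enough to count them, because it has logarithmic terms at nondegenerate neckpinches. We replace its derivative by a regular function $f(\vp,z)$.

In Section \ref{sec-step} we compare the rescaled flow with its linearization over one long time step. In Section \ref{sec-modes} we show that a neck dominated by positive modes is not centered at a singularity, while a neck dominated by $\psi_2$ contains exactly one.

In Section \ref{sec-coord} we fit formal solutions of very high order to the flow, for as long as $u=O(e^{-\delta\tau})$. The fitted coefficients converge much faster than their derivatives with respect to the frame can grow. This gives coefficients $\Gamma(\vp,g)\in V_0$ which are $C^\ell$ in $g$ and Lipschitz in $\vp$, for any prescribed $\ell$. Neither rotational symmetry nor an explicit normal form is needed.

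In Section \ref{sec-f} we choose the frame at height $z$ so that $\Gamma=f\psi_1+q\psi_2$. Sliding it along the axis shows that $t'\approx f$ and $f'\approx 2q$. This identifies the zeros of $f$ with the singular points. In Section \ref{sec-init} we show that initial perturbations move the Taylor coefficients of $f$ independently. The polynomial $P_\vp'$ is then obtained from $f$ by the division theorem.

Constants may change from line to line, and $\tau^C$ stands for a fixed power of $\tau$.

\section{One step of the rescaled flow}\label{sec-step}

On a time interval $[\tau,\tau+T]$, derivatives and parabolic H\"older norms are taken in the variables $(\theta,e^{-s/2}y,s)$, $0\le s\le T$. In these variables \eqref{eq-u} has bounded coefficients.

\begin{lemma}\label{lem-graph}
Let $T,\eta>0$ and $j\ge0$. Suppose that $K(\tau)$ is a graph on $|y|\le R$, where $\tau$ and $R$ are sufficiently large and $\sup|u|$ is sufficiently small. Then for $0\le s\le T$ the set $K(\tau+s)$ is a graph on $|y|\le e^{s/2}R/2$. There, $u$ and its derivatives of order at most $j$ are bounded by $\eta$.
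\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples and translate each along the axis to a point where the claim fails. By (K1) the unrescaled flows, normalized to start at time $-1$, subconverge. The limit is the cylinder at time $-1$, hence is the shrinking cylinder afterwards, and the convergence is smooth. No other part of the flow can enter the region, since $K^\vp_t$ decreases. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem-lin}
Given $T,B\ge1$ there are $\eta_0,C>0$ with the following property. Let $R\geq10$ and $D=\{0\le s\le T,\ |y|\le e^{s/2}R\}$. Suppose that
\[
w_s=\cL w+\cA w+F\quad\text{on }D,
\]
where $\cA$ is a second order operator whose coefficients have $C^{1/2}$ norm $\eta\le\eta_0$. Suppose that $w(0)=h$ on $|y|\le R$, with $h\in\cX$. Then for $0\le s\le T$,
\[
\|w(s)-e^{s\cL}h\|_{e^{s/2}R/2}\le C\eta\|h\|+C\|F\|_*+Ce^{-BR}\bigl(\|h\|+\sup_D|w|\bigr).
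\]
Here $\|F\|_*$ is the supremum of $e^{-|y|}$ times the $C^{1/2}$ norm of $F$ on backward unit cubes. The same bound holds for the parabolic $C^{2,1/2}$ norms on such cubes.
\end{lemma}

\begin{proof}
The difference $w-e^{s\cL}h$ vanishes at $s=0$. It solves the same equation with forcing $F+\cA e^{s\cL}h$, whose norm is at most $\|F\|_*+C\eta\|h\|$. On the lateral boundary it is at most $\sup|w|+C\|h\|\exp(e^{T/2}R)$.

Let $B'=4(B+e^{T/2})$. If $C_1$ is large, then $\partial_s-\cL-\cA$ applied to $e^{C_1s}\cosh y$ is at least $\cosh y$, and $e^{C_1s}\cosh(B'e^{-s/2}y)$ is a supersolution. The first function absorbs the forcing and the second absorbs the boundary values. On $|y|\le\frac34e^{s/2}R$ the second is at most $2e^{-B'R/4}$ times its boundary value. The maximum principle gives the weighted supremum bound there, and the Schauder estimates give the rest.
\end{proof}

Fix $\epsilon\in(0,\frac12]$ and put $R(\sigma)=\epsilon|\log\sigma|$. We call $K(\tau)$ \emph{$\sigma$-flat} if it is a graph on $|y|\le R(\sigma)$ with $\|u\|_{R(\sigma)}\le\sigma$. Constants may depend on $\epsilon$.

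Suppose that $K(\tau)$ is $\sigma$-flat and $e^{T/2}\ge16$. Apply Lemmas \ref{lem-graph} and \ref{lem-lin} to $w=u$, with $B>1/\epsilon$ large. As $\sigma\to0$ and $\tau\to\infty$ we get
\begin{equation}\label{eq-step}
\|u(\tau+T)-e^{T\cL}u(\tau)\|_{4R(\sigma)}=o(\sigma).
\end{equation}
By interior estimates, all derivatives of $u$ are $O(\sigma)$ in the norm $|\cdot|_{3R(\sigma)}$ at times near $\tau+T$. We may therefore integrate \eqref{eq-move}. Shift the frame along the axis by a bounded rescaled amount $\zeta$. Then change it by a rescaled time shift $s_0$, a transversal shift $\xi$ and a rotation $\omega=O(\sigma)$, of total size $d=|s_0|+|\xi|+|\omega|=o(1)$. At time $\tau+T$ the new graph function is
\begin{equation}\label{eq-shift}
u(\theta,y+\zeta)-s_0\psi_0-\xi\cdot\theta-y\,\omega\cdot\theta+o(d)\qquad\text{in the norm }\|\cdot\|_{2R(\sigma)}.
\end{equation}

\begin{lemma}\label{lem-base}
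Let $X_0$ be a degenerate neckpinch and $p_0=(0,g_0)$. There is $\delta>0$ such that the rescaled flow of $p_0$ is $e^{-3\delta\tau}$-flat, with $\epsilon=\frac12$, for all large $\tau$.
\end{lemma}

\begin{proof}
For each fixed $\sigma$ the flow is eventually $\sigma$-flat, and it is $O(e^{-c\tau})$ on compact sets. By \eqref{eq-step} and \eqref{eq-ehr}, if $K(\tau)$ is $\sigma$-flat with $\sigma$ small, then $K(\tau+T)$ is $(\sigma/2+Ce^{-c\tau})$-flat. Now iterate.
\end{proof}

We fix such a $\delta$, with $\delta<\frac16$ and $3\delta<\mu$.

\section{Necks with a dominant positive or neutral mode}\label{sec-modes}

The two propositions of this section let us read off singular points from the shape of a neck at a single scale.

\begin{proposition}\label{prop-unst}
Suppose that the center of the frame is a singular point, and that $K(\tau)$ is $\sigma$-flat. Then $\Pi_+u(\tau)=o(\sigma)$ as $\sigma\to0$ and $\tau\to\infty$.
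\end{proposition}

\begin{proof}
Suppose that $|\Pi_+u|\ge c\sigma$ along a sequence; we may take $c>0$ small. The operator $e^{T\cL}$ expands the range of $\Pi_+$ by at least $e^{T/2}$. It is bounded on the kernel of $\Pi_+$ independently of $T$, by \eqref{eq-semi}. Fix $T$ large. By \eqref{eq-step} there is $\sigma_1>0$ with the following property. If $K(\tau)$ is $\sigma$-flat with $\sigma\le\sigma_1$, and $|\Pi_+u|\ge c\sigma$, then both statements hold at time $\tau+T$ with $\sigma$ replaced by
\[
\sigma'=|\Pi_+u(\tau+T)|/(2c)\in[2\sigma,C\sigma].
\]
Iterate until $\sigma$ first exceeds $\sigma_1$. The number of steps tends to infinity along the sequence. Dilate so that the last time becomes $\tau=0$, and pass to a limit by (K1).

The limit is singular at the origin, it has $\Pi_+u(0)\ne0$, and it is $C2^{-l}$-flat at time $-lT$ for all large $l$. By (K2) it is not an oval. It is not a bowl, because a bowl has no singular points. So it is a shrinking cylinder with the given axis, singular at the origin. Then $u\equiv0$, a contradiction.
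\end{proof}

\begin{proposition}\label{prop-neut}
Consider a sequence of flows and frames, with times $\tau\to\infty$ and nonzero numbers $\beta\to0$, such that $K(\tau)$ is a graph on $|y|\le R(|\beta|)$ and
\[
\|u-\beta\psi_2\|_{R(|\beta|)}=o(\beta).
\]
Let $r=e^{-\tau/2}$ and $\Lambda\ge1$. Far enough along the sequence, there is exactly one singular point within parabolic distance $\Lambda r$ of the center, and its distance is $o(r)$. It is a nondegenerate neckpinch if $\beta>0$, and a round point if $\beta<0$.
\end{proposition}

\begin{proof}
\emph{Step 1: following the neck.} We choose $T$ large, then $\kappa$ small, then $\sigma_1$ small. Put $\tau_k=\tau+kT$ and $r_k=e^{-\tau_k/2}$. Suppose that in a frame with center $Y_k$ we have
\[
\|u(\tau_k)-\beta_k\psi_2\|_{R(|\beta_k|)}\le\kappa_k|\beta_k|,\qquad \kappa_k\le\kappa,\quad|\beta_k|\le\sigma_1 .
\]
Below, $o(1)$ is small with $\beta_k$ and $1/\tau_k$. By \eqref{eq-step} and \eqref{eq-semi},
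\begin{equation}\label{eq-neut}
u(\tau_{k+1})=\beta_k\bigl(\psi_2+h_0+h_-+o(1)\bigr).
\end{equation}
Here $h_0\in V_0$ has size $O(e^T\kappa_k)$, its $\psi_2$ coefficient is $O(\kappa_k)$, and $\|h_-\|\le Ce^{-\mu T}\kappa_k$.

An axial shift of size $O(e^T\kappa_k)$ removes the $\psi_1$ component of $\psi_2+h_0$. By \eqref{eq-shift}, a further change of frame with $d=O(\beta_k)$ removes its $\psi_0$, $\theta_i$ and $y\theta_i$ components. In the new frame the same hypothesis holds with
\[
\beta_{k+1}=(1+O(\kappa_k))\beta_k,\qquad \kappa_{k+1}=\tfrac12\kappa_k+o(1)\le\kappa,
\]
and $Y_{k+1}$ is within $r_{k+1}/20$ of $Y_k$. We continue while $|\beta_k|\le\sigma_1$. The sign of $\beta_k$ never changes.

\emph{Step 2: locating singular points.} Let $Y$ be a singular point within $\Lambda r_k$ of $Y_k$. At this scale the flow is close to the shrinking cylinder. By (K1), the time and transversal displacements $s_0,\xi$ of $Y$ at scale $r_{k+1}$ have size $d=o(1)$. Let $\zeta$ be the axial displacement. By \eqref{eq-neut}, \eqref{eq-shift} and Proposition \ref{prop-unst} applied at $Y$,
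\[
\beta_k\bigl(2\zeta\psi_1+\zeta^2\psi_0+O(\kappa_k)\bigr)-s_0\psi_0-\xi\cdot\theta=o(d+|\beta_k|).
\]
Hence $d=O(\beta_k)$ and $|\zeta|\le C(\Lambda,T)\kappa_k+o(1)$. We use this with the given $\Lambda$ for $k=0$, where $\kappa_0=o(1)$, and with $\Lambda=1$ for $k\geq1$. If $\kappa$ is small, it follows that every singular point within $\Lambda r$ of $Y_0$ is within $o(r)$ of $Y_0$, and within $r_k$ of $Y_k$ for all $k\ge1$.

\emph{Step 3: the iteration never stops.} In this case the $Y_k$ converge to a point $Y_\infty$, which by Step 2 is the only possible singular point. The flow is close to a cylinder about $Y_\infty$ at every scale $r_k$. So $Y_\infty$ is singular, and by (K1) it is a neckpinch.

On $|y|\le10$, the graph of $\beta_k(\psi_2+O(\kappa))$ has distance at least $c|\beta_k|$ from every round cylinder. Hence $\beta_k\to0$. Then $\kappa_k\to0$ and $\beta_{k+1}/\beta_k\to1$, so the convergence is not exponential. The neckpinch is nondegenerate, and (K3) forces $\beta>0$.

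\emph{Step 4: the iteration stops.} Suppose that this happens for infinitely many members of the sequence. The last index $k$ then tends to infinity. Dilate about $Y_k$ by $r_k^{-1}$ and pass to a limit, whose blow-down is $S^{n-1}\times\R$.

At $l$ steps back, the rescaled limit has distance at least $c\sigma_1(1+C\kappa)^{-l}$ from every round cylinder on $|y|\le10$. This is much larger than $e^{-lT/2}$. By (K2) the limit is an oval, and $\beta<0$. The approximating flows therefore have a closed strictly convex component, which shrinks to a round point \cite{Hu}, and they have no other singular point within $r_k$ of $Y_k$. Step 2 completes the proof.
\end{proof}

Step 4 also shows that these round points form through ancient ovals, as in Theorem 1.2 of \cite{ADS3}.

\section{Coordinates for the nonnegative modes}\label{sec-coord}

From now on $X_0$ is a degenerate neckpinch and $\ell$ is a large integer. We only use rotations $Q$ which turn $e$ slightly, in a plane containing $e$. The frames near $g_0$ then form a ball of dimension $2n+2$.

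\begin{proposition}\label{prop-gamma}
There are a neighborhood $\cO$ of $p_0$, times $\tau_k=\tau_0+kT$, radii $R_k=\delta e^{-T/2}\tau_k$, a map $\Gamma:\cO\to V_0$, and an exit index $k_*:\cO\to\mathbb N\cup\{\infty\}$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item We have $k_*(p_0)=\infty$, and $k_*(p)\to\infty$ as $p\to p_0$. If $k_*(p)=\infty$, then $\Gamma(p)=0$ and the center is a degenerate neckpinch with axis $Qe$.
\item The map $\vp\mapsto\Gamma(\vp,\cdot)$ is Lipschitz with values in $C^\ell$. If $k_*(p)=\infty$ and the center lies at the first singular time of its flow, then the $\partial_g^j\Gamma$, $j<\ell$, are strictly differentiable at $p$.
\item For $k\le k_*(p)$ the set $K(\tau_k)$ is a graph on $|y|\le R_k$, and
\[
\|u(\tau_k)-e^{\tau_k\cL}\Gamma\|_{R_k}=o(e^{-\delta\tau_k}),\qquad |e^{\tau_k\cL}\Gamma|\le Ce^{-\delta\tau_k}.
\]
If $k=k_*<\infty$ is large, then also $|e^{\tau_k\cL}\Gamma|\ge ce^{-\delta\tau_k}$.
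\item Let $k\le k_*(p)$ and let $\tilde p$ be sufficiently close to $p$. Write $\partial u$ and $\partial\Gamma$ for the differences of $u(\tau_k)$ and of $\Gamma$ at $\tilde p$ and $p$, divided by $\operatorname{dist}(p,\tilde p)$. Then
\begin{equation}\label{eq-D}
\Pi_0\,\partial u=e^{\tau_k\cL}\partial\Gamma+o(|\partial u|_{R_k})+O(e^{(1-\ell)\tau_k}).
\end{equation}
\end{enumerate}
The $o(\cdot)$ terms refer to $k\to\infty$ and are uniform in $p$.
\end{proposition}

Put $N=6\ell+4$. Let $\Pi$ be the projection onto the span $V$ of the eigenfunctions with eigenvalue greater than $-N-1$. We choose $T$ large depending on $N$, and then $\tau_0$ large.

\subsection{Approximate solutions}
Fix $J$ with $(J-1)\delta\ge N+2$.

\begin{lemma}\label{lem-formal}
There is a polynomial $U(b,\tau)$ in $(b,\tau,\theta,y)$, where $b\in V$, of the form $U=b+(\text{terms of degree}\ge2\text{ in }b)$, with the following property. Along $\dot b=\cL b$, the error $E=\frac{d}{d\tau}U-\cL U-\cE(U)$ vanishes to order $J$ at $b=0$. In particular, for $|b|\le Ce^{-\delta\tau}$ and $|y|\le\tau$, the quantities $E$ and $D_bE$ and their derivatives in $(\theta,y,\tau)$ are $O(e^{-(N+1)\tau})$.
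\end{lemma}

\begin{proof}
Write $b=e^{\tau\cL}c$, and expand \eqref{eq-u} in monomials $c^\alpha$ in the coordinates of $c$ with respect to an eigenbasis. Let $\lambda_\alpha$ be the sum of the eigenvalues occurring in $c^\alpha$. The Taylor terms of $\cE$ map polynomials to polynomials. So, inductively, the coefficient $U_\alpha$ must solve
\[
(\partial_\tau-\cL)U_\alpha=e^{\lambda_\alpha\tau}\cdot(\text{a polynomial in }\tau,\theta,y).
\]
Every polynomial in $(\theta,y)$ is a finite sum of eigenfunctions. Hence there is a solution of the same form; resonances only raise the degree in $\tau$. Keep the terms with $|\alpha|<J$.
\end{proof}

\subsection{Fitting the flow}
On $|b|\le e^{-\delta\tau_k/2}$ the map $b\mapsto\Pi U(b,\tau_k)$, with cutoff at $R_k$, has derivative $I+o(1)$ and higher derivatives $O(\tau_k^C)$. So if $\|u(\tau_k)\|_{R_k}\le Ce^{-\delta\tau_k}$, there is a unique $b^k$ in this ball with
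\begin{equation}\label{eq-fit}
\Pi w_k=0,\qquad w_k:=u(\tau_k)-U(b^k,\tau_k).
\end{equation}
By Lemma \ref{lem-base} we can choose $\cO$, a product of balls, so that $\|u(\tau_0)\|_{R_0}\le2e^{-3\delta\tau_0}$ on $\cO$, and so that $u$ is also small on a slightly larger spacetime region. Then $|b^0|+\|w_0\|_{R_0}\le e_0:=C_0e^{-3\delta\tau_0}$, where $C_0$ depends only on $N$ and $n$. Put
\[
e_k=e_0e^{-N(\tau_k-\tau_0)},\qquad
\cO_k=\{p\in\cO:\ |\Pi_0b^j|<e^{-\delta\tau_j}\text{ for }j\le k\}.
\]
Note that $e^{-N\tau_k}\le e_k\le C_0e^{-3\delta\tau_k}$.

\begin{lemma}\label{lem-fit}
On $\cO_k$ the vector $b^{k+1}$ is defined. With $\Delta_k=b^{k+1}-e^{T\cL}b^k$ we have
\[
|\Delta_k|+\|w_{k+1}\|_{R_{k+1}}\le e_{k+1},\qquad |b^{k+1}-\Pi_0b^{k+1}|\le Ce^{-3\delta\tau_{k+1}}.
\]
\end{lemma}

\begin{proof}
We use induction on $k$. On $\cO_k$ we have $|b^k|\le Ce^{-\delta\tau_k}$ and $\|w_k\|_{R_k}\le e_k$. So $u(\tau_k)$ is uniformly small on $|y|\le R_k$, and Lemma \ref{lem-graph} applies. The function $w(s)=u(\tau_k+s)-U(e^{s\cL}b^k,\tau_k+s)$ solves
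\begin{equation}\label{eq-w}
w_s=\cL w+\cA w-E,\qquad \cA=\int_0^1D\cE(U+\varsigma w)\,d\varsigma ,
\end{equation}
and the coefficients of $\cA$ are $o(1)$. Apply Lemma \ref{lem-lin} with radius $R_k/2$, with $h=\chi w_k$, and with $B$ so large that $e^{-BR_k/4}\le e^{-(N+1)\tau_k}$. Since $\Pi h=0$, \eqref{eq-semi} gives
\[
\|w(T)\|_{R_{k+1}}\le\bigl(C_Ne^{-(N+1)T}+o(1)\bigr)e_k ,
\]
where $o(1)\to0$ as $\tau_0\to\infty$. We also get $\|w(s)\|\le Ce_k$ on $|y|\le e^{s/2}R_k/4$. Next,
\begin{equation}\label{eq-upd}
w_{k+1}=w(T)-\mathcal M\Delta_k,\qquad \mathcal M=\int_0^1D_bU(e^{T\cL}b^k+\varsigma\Delta_k,\tau_{k+1})\,d\varsigma .
\end{equation}
Since $\Pi w_{k+1}=0$ and $\Pi\mathcal M=I+o(1)$, we get $|\Delta_k|+\|w_{k+1}\|\le C_N\|w(T)\|$. The constants $C_N$ do not depend on $T$, so the first claim follows for large $T$. The second follows by summing the $\Delta_j$, because $3\delta<\mu$.
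\end{proof}

\subsection{Dependence on the data}
Let $(\vp,g)$ and $(\tilde\vp,g)$ be nearby points of the open set $\cO_k$, and let $d=\|\vp-\tilde\vp\|$. On the graphical regions the rescaled speed of the flow is bounded. So \eqref{eq-lip} gives $|u-\tilde u|\le Ce^{\tau}d$. By interior estimates the same bound holds for all derivatives, on slightly smaller regions; at the start of a step we use the region of the preceding step. By \eqref{eq-move}, each derivative in $g$ costs a factor $e^\tau\tau^C$. With \eqref{eq-fit} we obtain, for $i\le k+1$,
\begin{equation}\label{eq-crude}
|\partial_g^jb^i|\le C_je^{j\tau_i}\tau_i^{C_j},\qquad
|\partial_g^j(b^i-\tilde b^i)|\le C_j\,d\,e^{(j+1)\tau_i}\tau_i^{C_j}.
\end{equation}
The exponential rates here do not depend on $N$.

\begin{lemma}\label{lem-diff}
We have $|\Delta_k-\tilde\Delta_k|\le Cd\,e^{(2-N)\tau_k}$.
\end{lemma}

\begin{proof}
Let $W=w-\tilde w$ and $W_k=w_k-\tilde w_k$. By \eqref{eq-w},
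\[
W_s=\cL W+\cA W+(\cA-\tilde\cA)\tilde w-(E-\tilde E).
\]
The coefficients of $\cA-\tilde\cA$, and $W$ itself, are $O(de^{\tau_k}\tau_k^C)$. We also have $\|\tilde w\|\le Ce_k$, and $E-\tilde E$ is controlled by Lemma \ref{lem-formal} and \eqref{eq-crude}. Since $\Pi W_k=0$, Lemma \ref{lem-lin} with radius $R_k/4$ gives
\[
\|W(T)\|_{R_{k+1}}\le\bigl(C_Ne^{-(N+1)T}+o(1)\bigr)\|W_k\|_{R_k}+Cde^{2\tau_k}e_k .
\]
Subtract the two versions of \eqref{eq-upd}, using $\mathcal M-\tilde{\mathcal M}=O(de^{\tau_k}\tau_k^C)$ and $|\tilde\Delta_k|\le e_k$. We find
\[
|\Delta_k-\tilde\Delta_k|+\|W_{k+1}\|_{R_{k+1}}\le e^{-NT}\|W_k\|_{R_k}+Cde^{2\tau_k}e_k .
\]
By induction, $\|W_k\|_{R_k}\le C_1de^{2\tau_k}e_k$ for a sufficiently large $C_1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gamma}]
Let $\eta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\gamma^k=e^{-\tau_k\cL}\Pi_0b^k$ and
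\[
G_k=(\gamma^{k+1}-\gamma^k)\prod_{j\le k}\eta\bigl(e^{2\delta\tau_j}|\Pi_0b^j|^2\bigr),\qquad \Gamma=\gamma^0+\sum_{k\ge0}G_k .
\]
The function $G_k$ is supported in $\cO_k$, and we extend it by zero. Let $k_*$ be the first $k$ with $|\Pi_0b^k|>\frac12e^{-\delta\tau_k}$. Lemma \ref{lem-base} gives $k_*(p_0)=\infty$, and continuity gives $k_*\to\infty$ as $p\to p_0$.

Since $|\gamma^{k+1}-\gamma^k|\le|\Delta_k|$, Lemmas \ref{lem-fit} and \ref{lem-diff} and \eqref{eq-crude} bound $G_k$ and its Lipschitz constant in $\vp$ by
\[
Ce^{(2-N)\tau_k}\ \text{ in the $C^0$ norm in $g$},\qquad Ce^{(4\ell+2)\tau_k}\ \text{ in the $C^{2\ell}$ norm in $g$}.
\]
Here local Lipschitz bounds suffice, because $\vp$ ranges over a convex set. By interpolation and the choice of $N$, both quantities are at most $Ce^{-\ell\tau_k}$ in the $C^\ell$ norm. This proves the first part of (ii). Under the hypothesis of the second part, the flow is smooth at each of the times $t-e^{-\tau_k}$. So each $G_k$ is smooth near $p$, while the tail of the series has arbitrarily small Lipschitz constant. This proves (ii).

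For $k\le k_*$ the cutoffs with index $j<k$ equal $1$ at $p$, and $\eta'$ vanishes there. Thus $\Gamma-\gamma^k$ and its difference quotients at $p$ are $O(e^{-\ell\tau_k})$. Lemma \ref{lem-fit} gives $u(\tau_k)=\Pi_0b^k+o(e^{-\delta\tau_k})$, and (iii) follows. If $k_*=\infty$, then (iii) gives $\Gamma=0$ and exponential convergence, which completes (i). Finally, \eqref{eq-fit} gives $\Pi\,\partial u=(I+o(1))\partial b^k$. Applying $\Pi_0$ yields \eqref{eq-D}.
\end{proof}

\section{The reduced function and its zeros}\label{sec-f}

\subsection{Centering}
Consider a motion of the frame at $p_0$ with $v=0$, along which the $\psi_0$, $\theta_i$ and $y\theta_i$ components of $\Gamma$ have zero derivative. Taking these components in \eqref{eq-move} and \eqref{eq-D} shows that
\[
S:=|\dot t|e^{\tau_k}+|\xi|e^{\tau_k/2}+|\omega|
\]
is $o(S)$ as $k\to\infty$. So the motion is trivial. By the implicit function theorem, for small $(\vp,z)$ there is a unique frame $g(\vp,z)$ near $g_0$, with center at height $z$, such that
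\[
\Gamma(\vp,g(\vp,z))=f(\vp,z)\,\psi_1+q(\vp,z)\,\psi_2 .
\]
We write $Y(\vp,z)=(x(\vp,z),t(\vp,z))$ for its center. The functions $g,f,q$ are Lipschitz in $\vp$ with values in $C^{\ell-1}$, and $g(0,0)=g_0$. We often suppress $\vp$, and a prime denotes $\partial_z$.

Define the \emph{exit scale} $r=r(\vp,z)=e^{-\tau_{k_*}/2}$, with $r=0$ if $k_*=\infty$. It tends to zero as $(\vp,z)\to0$.

\begin{lemma}\label{lem-rel}
Let $v$ and $\xi$ be the axial and transversal velocities of $z\mapsto g(z)$. If $r=0$, then $f=q=f'=t'=\xi=0$. For $r>0$ we have, as $r\to0$,
\begin{gather}
cr^{2\delta}\le|f|/r+|q|\le Cr^{2\delta},\label{eq-r}\\
t'=vf+o(r^{1+2\delta}),\qquad f'=2vq+o(r^{2\delta}),\label{eq-tf}\\
r^{1+2\delta}\le C\bigl(|f|+|f'|^{1+1/(2\delta)}\bigr).\label{eq-rf}
\end{gather}
Moreover $v\to1$ as $(\vp,z)\to0$. On any small disc of fixed size about $x(z)$, nearly orthogonal to the axis, the maximum of $\vartheta_\vp$ is $t(z)+o(r^2)$.
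\end{lemma}

\begin{proof}
Estimate \eqref{eq-r} is Proposition \ref{prop-gamma}(iii). Let $\tau=\tau_{k_*}$ and $\sigma=e^{-\delta\tau}$. The same statement gives $u_y=fe^{\tau/2}\psi_0+2q\psi_1+o(\sigma)$. Insert this in \eqref{eq-move} and \eqref{eq-D}, where $\partial\Gamma=f'\psi_1+q'\psi_2$. All velocities are bounded, and $\sigma e^{\tau/2}\to\infty$. So the positive modes give
\[
e^\tau(vf-t')\psi_0+e^{\tau/2}(2vq-f')\psi_1-e^{\tau/2}\xi\cdot\theta
=o\bigl(\sigma e^{\tau/2}+|t'|e^\tau+|\xi|e^{\tau/2}\bigr).
\]
Since $|f|e^\tau\le C\sigma e^{\tau/2}$, the $\psi_0$ and $\theta$ components show that the right side is $o(\sigma e^{\tau/2})$. This gives \eqref{eq-tf}. If $r=0$, we use the same identity at $\tau_k$ and let $k\to\infty$. In particular $\xi(0,0)=0$, so $v(0,0)=1$. Estimate \eqref{eq-rf} follows from \eqref{eq-r} and \eqref{eq-tf}.

At scale $r$ the flow is close to the cylinder which vanishes at time $t(z)$. So by (K1) the maximum of $\vartheta_\vp$ over the part of the disc within $Cr$ of $x(z)$ is $t(z)+o(r^2)$. The other points of the disc lie outside the neck at one of the times $t(z)-e^{-\tau_k}$, $k\le k_*$, so they are reached earlier. If $r=0$, the maximum is exactly $t(z)$.
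\end{proof}

\subsection{The order of a neckpinch}

\begin{lemma}\label{lem-order}
Let $3\le j\le\ell-2$, and suppose that $f(z_1+s)=ja_*s^{j-1}+O(s^j)$, where $a_*$ may be zero. Then $Y(z_1)$ is a degenerate neckpinch, and its pinch function is
\[
\cT(\zeta)=t(z_1)+v(z_1)^{1-j}a_*\zeta^j+o(\zeta^j).
\]
\end{lemma}

\begin{proof}
By \eqref{eq-rf} we have $r(z_1)=0$, so $Y(z_1)$ is a degenerate neckpinch. Since $f'=O(s^{j-2})$, \eqref{eq-rf} also gives $r(z_1+s)^{1+2\delta}=O(s^{j-1})$. As $\delta<\frac16$ and $j\ge3$, this implies $r^2=o(s^j)$. By \eqref{eq-tf},
\[
t(z_1+s)=t(z_1)+v(z_1)a_*s^j+o(s^j).
\]
Along the axis of the neckpinch, $x(z_1+s)$ has coordinate $\zeta=v(z_1)s+o(s)$. The last statement of Lemma \ref{lem-rel} finishes the proof.
\end{proof}

We have $f=f'=0$ at $(\vp,z)=(0,0)$, and $\ell$ is arbitrary. So the lemma shows that every degenerate neckpinch has an order. From now on $X_0$ has finite order $m$, and $\ell$ is large in terms of $m$. By the lemma,
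\begin{equation}\label{eq-f0}
f(0,z)=ma\,z^{m-1}+O(z^m).
\end{equation}

\subsection{Zeros and singular points}

\begin{proposition}\label{prop-zeros}
There is a neighborhood $\cN$ of $X_0$ such that, for small $\vp$, the singular points in $\cN$ correspond bijectively to the zeros of $f(\vp,\cdot)$ near $0$, in the same order along the axis. A multiple zero $z_1$ corresponds to the degenerate neckpinch $Y(z_1)$. A simple zero $z_1$ corresponds to a singular point within $o(r(z_1))$ of $Y(z_1)$. This is a nondegenerate neckpinch if $f'(z_1)>0$, and a round point if $f'(z_1)<0$.
\end{proposition}

\begin{proof}
All limits refer to sequences with $(\vp,z)\to0$. By \eqref{eq-f0}, the zeros of $f(\vp,\cdot)$ near $0$ tend to $0$ with $\vp$.

At a multiple zero $r=0$, by \eqref{eq-rf}, and Proposition \ref{prop-gamma}(i) applies. At a simple zero $z_1$ we have $r>0$. Also $|q|$ is comparable to $r^{2\delta}$, and $f'=(2+o(1))q$. At the exit time $u=q\psi_2+o(q)$. So Proposition \ref{prop-neut} gives a singular point of the stated type at distance $o(r)$ from $Y(z_1)$, and it is the only one within any bounded multiple of $r$.

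Since $f'$ is Lipschitz and $r=o(r^{2\delta})$, there is no other zero within $r(z_1)$ of $z_1$. Hence distinct zeros give distinct singular points, in the same order.

It remains to show that every singular point $X$ near $X_0$ arises in this way. Let $z$ be its height, let $r=r(z)$, and let $D$ be its parabolic distance from $Y(z)$. Suppose that $D>0$ and $D\ge cr$ along a sequence. By Proposition \ref{prop-gamma}(iii), the flows dilated about $Y(z)$ by $D^{-1}$ converge to the shrinking cylinder. The points $X$ subconverge to a singular point of the cylinder which has height zero and distance one from the origin. There is no such point. Thus either $r=0$ and $X=Y(z)$ comes from a multiple zero, or $r>0$ and $D=o(r)$.

In the second case let $\sigma=r^{2\delta}$. Recenter at $X$ at the exit time, using \eqref{eq-shift} with $\zeta=o(1)$ and $\omega=0$. Proposition \ref{prop-unst} gives
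\[
r^{-1}f\psi_1-s_0\psi_0-\xi\cdot\theta=o(\sigma+|s_0|+|\xi|).
\]
Therefore $f(z)=o(r\sigma)$, and by \eqref{eq-r} $|q(z)|$ is comparable to $\sigma$. The functions $q$ and $f'$ are Lipschitz. So on $[z-r,z+r]$ we have $q=(1+o(1))q(z)$ and $f'=(2+o(1))q(z)$. Hence $f$ has a simple zero $z_1=z+o(r)$.

On the same interval, \eqref{eq-r} shows that the exit scale is comparable to $r$, and \eqref{eq-tf} shows that $t'=o(r)$. So $X$ is within $O(r(z_1))$ of $Y(z_1)$, and it is the singular point that corresponds to $z_1$.
\end{proof}

\section{Perturbations at the initial time}\label{sec-init}

In this section $t_0$ is the first singular time. By Proposition \ref{prop-gamma}(ii) and the implicit function theorem, the Taylor coefficients $\partial_z^if(\vp,0)$, $i\le m$, are strictly differentiable at $\vp=0$.

\begin{proposition}\label{prop-onto}
The derivative at $\vp=0$ of $\vp\mapsto(\partial_z^if(\vp,0))_{0\le i\le m-3}$ is onto.
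\end{proposition}

A smooth function $\dot\vp$ on $M_0$ generates a solution of the linearized flow for $t<t_0$. Let $\dot u$ be the corresponding variation of $u$ in the frame $g_0$.

\begin{lemma}\label{lem-jac}
For $1\le j\le m-2$ there is $\dot\vp$ such that $\dot u(\tau_k)=e^{(1-j/2)\tau_k}(\psi_j+o(1))$ in the norm $\|\cdot\|_{R_k}$.
\end{lemma}

\begin{proof}
Let $\nu=1-j/2$, and let $\Pi^\nu$ be the projection onto the span $V^\nu$ of the modes with eigenvalue at least $\nu$. By \eqref{eq-semi} we may assume that $T$ was chosen so large that $e^{T\cL}(1-\Pi^\nu)$ has norm much smaller than $e^{\nu T}$. Fix a large index $k_0$.

The solution operator of the linearized flow from time $0$ to time $t_0-e^{-\tau_{k_0}}$ has dense range in $C^\infty$. Indeed, a distribution annihilating the range gives a solution of the adjoint equation that vanishes at time $0$. It vanishes identically by backward uniqueness \cite{LM}. So we can choose $\dot\vp$ linearly in $\alpha\in V^\nu$ so that, at this time and on the whole hypersurface, the solution is as close as we like to the normal field with $\dot u=\chi\alpha$.

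The mean curvature is a positive solution of the linearized equation. So the maximum principle gives $|\dot u(\tau)|\le C\tau_{k_0}^Ce^{\tau-\tau_{k_0}}|\alpha|$ on the graphical regions, for $\tau\geq\tau_{k_0}$.

Put $\alpha_k=\Pi^\nu\dot u(\tau_k)$ and $n_k=\|\chi\dot u(\tau_k)-\alpha_k\|$. By Lemma \ref{lem-base}, the coefficients of $D\cE(u)$ are $O(e^{-\delta\tau})$ on $|y|\le\delta\tau$. Lemma \ref{lem-lin}, with $B$ large, gives
\[
|\alpha_{k+1}-e^{T\cL}\alpha_k|\le\varepsilon_k,\qquad n_{k+1}\le\tfrac12e^{\nu T}n_k+\varepsilon_k,
\]
where $\varepsilon_k=Ce^{-\delta\tau_k}(|\alpha_k|+n_k)+Ce^{-\ell\tau_k}|\alpha|$. Initially $\alpha_{k_0}=\alpha+o(|\alpha|)$ and $n_{k_0}=o(|\alpha|)$, as $k_0\to\infty$. By induction,
\[
n_k\le|\alpha_k|,\qquad |\alpha_k|\ge\tfrac12e^{\nu(\tau_k-\tau_{k_0})}|\alpha|,\qquad \varepsilon_k\le Ce^{-\delta\tau_k}|\alpha_k|.
\]
It follows that $n_k=o(|\alpha_k|)$, and that $\alpha\mapsto\alpha_k$ is invertible. The vectors $\hat\alpha_k=e^{-\nu\tau_k}\alpha_k$ therefore satisfy a linear recursion
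\[
\hat\alpha_k=\bigl(e^{-T(\cL-\nu)}+O(e^{-\delta\tau_k})\bigr)\hat\alpha_{k+1}.
\]
On $V^\nu$ the operator $e^{-T(\cL-\nu)}$ has norm one and fixes $\psi_j$, and the errors are summable. Solve backward from $\hat\alpha_{k_1}=\psi_j$ and let $k_1\to\infty$ along a subsequence. We obtain $\alpha$ with $\hat\alpha_k\to\psi_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-onto}]
Take $\dot\vp$ from Lemma \ref{lem-jac}. The difference quotients of $g,f,q$ along $\vp=\varsigma\dot\vp$ are bounded in $C^{\ell-1}$. So they converge in $C^{\ell-2}$ along a sequence $\varsigma\to0$. Let $\dot f$ be the limit for $f$. Its Taylor coefficients at $0$ are the derivatives we want to compute.

Let $r_k=e^{-\tau_k/2}$ and $z=\zeta r_k$, with $|\zeta|\le1$. By \eqref{eq-f0} and Lemma \ref{lem-rel} we have $r(0,z)=o(r_k)$ and $t(0,z)-t_0=o(r_k^2)$. So $k\le k_*$, and the flow is still smooth at time $t(0,z)-r_k^2$. At scale $r_k$, the frame $g(0,z)$ differs from $g_0$ by the axial shift $\zeta$ and a motion of size $o(1)$. Lemma \ref{lem-jac}, with Lemma \ref{lem-lin} for the nearby times and radii, and \eqref{eq-move} give
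\[
\partial u=r_k^{j-2}\psi_j(y+\zeta)-\dot tr_k^{-2}\psi_0-r_k^{-1}\xi\cdot\theta-y\,\omega\cdot\theta+o(r_k^{j-2}+S).
\]
Here $\dot t,\xi,\omega$ are the velocities of the frame with respect to $\varsigma$, and $S=|\dot t|r_k^{-2}+|\xi|r_k^{-1}+|\omega|$. The axial velocity is $o(|\xi|)$, because the height $z$ is fixed.

The $\psi_0$, $\theta_i$ and $y\theta_i$ components of \eqref{eq-D} give $S=O(r_k^{j-2})$. Since $H_j(y+\zeta)=\sum_i\binom ji\zeta^{j-i}H_i(y)$, the $\psi_1$ component gives
\[
r_k^{-1}\dot f(\zeta r_k)=r_k^{j-2}\bigl(j\zeta^{j-1}+o(1)\bigr).
\]
Thus $\dot f(z)=jz^{j-1}+o(z^{j-1})$. As $j$ runs from $1$ to $m-2$, these jets span all polynomials of degree at most $m-3$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

We use Mather's division theorem \cite{Ma} in the following form. Let $d=m-1$ and $W_c(z)=z^d+\sum_{i<d}c_iz^i$. There are continuous linear operators $F\mapsto\mathsf Q_F,\mathsf R_F$, from smooth functions supported in a fixed interval to smooth functions, such that
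\[
F(z)=\mathsf Q_F(z,c)\,W_c(z)+\sum_{i<d}\mathsf R_{F,i}(c)\,z^i .
\]
By continuity they extend, for large $\ell$, to bounded operators from $C^{\ell-1}$ to $C^m$ on bounded sets.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $F_\vp$ be $f(\vp,\cdot)$ times a fixed cutoff equal to $1$ near $0$, and put $\mathsf R(\vp,c)=\mathsf R_{F_\vp}(c)$. Then $\mathsf R(\vp,0)$ is the list of the first $d$ Taylor coefficients of $f(\vp,\cdot)$ at $0$. By \eqref{eq-f0}, $\mathsf R(0,0)=0$ and $\mathsf Q_{F_0}(0,0)=ma$. Differentiating the division identity in $c$ shows that $D_c\mathsf R(0,0)$ is triangular, with diagonal entries $-ma$.

The contraction principle now gives a Lipschitz solution $c(\vp)$ of $\mathsf R(\vp,c)=0$, with $c(0)=0$. Put $z_\vp=-c_{d-1}/d$, and define $P_\vp$ by
\[
P_\vp(0)=0,\qquad P'_\vp(s)=ma\,W_{c(\vp)}(z_\vp+s).
\]
This polynomial has no $s^{m-1}$ term, and its coefficients $A_j$ are Lipschitz in $\vp$. We have
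\begin{equation}\label{eq-prep}
f(\vp,z_\vp+s)=E_\vp(s)\,P_\vp'(s),
\end{equation}
where $E_\vp$ is bounded in $C^m$ and tends to $1$ as $(\vp,s)\to0$. Part (a) follows from Proposition \ref{prop-zeros} and Lemma \ref{lem-order}.

For (b) put $t_\vp=t(\vp,z_\vp)$. The critical points of $P_\vp$ lie in $|s|\le C\lambda$. There $f=O(\lambda^{m-1})$ and $f'=O(\lambda^{m-2})$, so $r^{1+2\delta}=O(\lambda^{m-1})$ by \eqref{eq-rf}. Hence $r=o(\lambda)$ and $r^2=o(\lambda^m)$. By \eqref{eq-tf} and \eqref{eq-prep},
\[
t(\vp,z_\vp+s)=t_\vp+P_\vp(s)+o(\lambda^m).
\]
Now (b) follows from Proposition \ref{prop-zeros}.

Suppose that $t_0$ is the first singular time. As $(\vp,c)$ and $(\tilde\vp,\tilde c)$ tend to $(0,0)$,
\[
\mathsf R(\vp,c)-\mathsf R(\tilde\vp,\tilde c)=\mathsf R(\vp,0)-\mathsf R(\tilde\vp,0)+D_c\mathsf R(0,0)(c-\tilde c)+o\bigl(\|\vp-\tilde\vp\|+|c-\tilde c|\bigr).
\]
So $c$ and $A$ are strictly differentiable at $0$. To first order $A_j=ma\,c_{j-1}/j$. By triangularity and Proposition \ref{prop-onto}, $DA(0)$ is onto. The inverse function theorem for strictly differentiable maps provides the bi-Lipschitz chart.

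Finally, let $X_0$ be the only singular point at time $t_0$. By (K1), for small $\vp$ the singular points outside $\cN$ occur later than some fixed time $t_1>t_0$. If $A(\vp)=0$, the only singular point in $\cN$ is $Y(\vp,z_\vp)$, so it lies at the first singular time. The preceding argument, with Taylor coefficients at $z_\vp$, shows that $A$ is strictly differentiable at $\vp$. Moreover $DA(\vp)$ is close to $DA(0)$. Hence $A^{-1}(0)$ is the graph of a function that is strictly differentiable at every point, and such a function is $C^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-peanut}]
The inner estimates in \cite[Section 2]{ADS3} show that the peanut converges exponentially to the cylinder. The intermediate estimates there trap its squared radius between two functions of the form $2(n-1)(t_0-t)-Kz^4$, with $K>0$. So $t_0-\cT(z)$ is comparable to $z^4$. Since the neckpinch has an order, $m=4$ and $a<0$.

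The peanut has no other singular point, so for small $\vp$ all singular points lie in $\cN$. The discriminant of $P'_\vp=-4|a|s^3+2A_2s+A_1$ has the sign of $\Delta$, and Theorem \ref{thm-main}(a) gives the four lists. The neckpinch comes first in (ii) and (iii), because a round point at the first singular time makes a connected flow vanish. In (iv) the flow vanishes at the maximum of $\vartheta_\vp$, which is a singular point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fold}]
Reversing the axis, we may assume $a>0$. Then $P_\vp=as^3+A_1s$, and the hypersurface is $A_1^{-1}(0)$. Orient the path so that $A_1(\vp_\epsilon)=-(\kappa+o(1))\epsilon$ with $\kappa>0$. For $\epsilon<0$ there are no critical points. For $\epsilon>0$ there are a minimum at $s_*=(|A_1|/3a)^{1/2}$ and a maximum at $-s_*$, and $P_\vp(-s_*)-P_\vp(s_*)=4as_*^3$. The claims follow from parts (a) and (b) of Theorem \ref{thm-main}.
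\end{proof}

\appendix
\section{The drift Laplacian in the weighted norm}\label{app}

Let $h\in\cX$. Mehler's formula reads $(e^{s\cL}h)(\theta,y)=e^s\,\bar h(\theta,e^{-s/2}y)$. Here $\bar h$ is obtained from $h$ by running the heat flow for time $s/\varrho^2$ in $\theta$, and for time $1-e^{-s}$ in $y$. So $e^{s\cL}$ is bounded on $\cX$, uniformly for bounded $s$. For $s>0$, all derivatives of $e^{s\cL}h$ are $O(\exp(e^{-s/2}|y|))\|h\|$, so $e^{s\cL}$ is compact. By the Gaussian decay of the kernel, for all $T,\eta>0$ there are $C$ and $R$ with
\begin{equation}\label{eq-ehr}
\|e^{T\cL}h\|\le\eta\|h\|+C\sup_{|y|\le R}|h| .
\end{equation}

The space $\cX$ is contained in $L^2(e^{-y^2/4})$ and contains all eigenfunctions of $\cL$. So the nonzero spectrum of the compact operator $e^{\cL}$ on $\cX$ is its $L^2$ spectrum, and there are no Jordan blocks. Let $\Pi_{>\nu}$ be the projection onto the eigenvalues greater than $\nu$. Splitting off the eigenvalue $\nu$, if it occurs, and applying the spectral radius formula to the remainder, we obtain
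\begin{equation}\label{eq-semi}
\|e^{s\cL}(1-\Pi_{>\nu})h\|\le C_\nu e^{\nu s}\|h\|\qquad(s\ge0).
\end{equation}

\end{document}
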